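\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}{Remark}[section]
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\bu}{\mathbf u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Variational structure and detached shocks]{Variational Structure and Detached Shocks for the Two-Dimensional Full Euler System at Every Supersonic Mach Number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global steady solutions of the full Euler system with a detached shock in front of a blunted wedge. The incoming Mach number may be any number larger than one, and the half angle of the wedge any angle below the detachment angle. The stand-off distance may be any sufficiently large number, and any positive number if the wedge is sharp. The shock is strictly convex, the flow behind it is subsonic and rotational, and the far field is the strong oblique shock. No such flow exists above the detachment angle. The proof rests on the classical equations for the flow angle and the pressure. In streamline coordinates they form an elliptic system containing no derivative of the entropy, so the vorticity created by the shock need not be small.
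\end{abstract}

\keywords{steady Euler equations, variational structure, detached shock, blunt body, free boundary, vorticity}
\subjclass[2020]{35Q31, 35R35, 35J20, 35M32, 76H05, 76L05}
\maketitle

\section{Introduction and main results}

\subsection{Background and motivation}
A uniform supersonic stream can pass a sufficiently thin wedge through either of two straight shocks attached to the tip, the weak shock and the strong shock (\cite{CF}). Attached shocks have a well developed theory. The stability of the transonic ones under small perturbations was proved in \cite{ChenFang} for potential flow and in \cite{Fang,YZ,CCF} for the full Euler system. The dynamical selection of the weak shock was studied for potential flow in \cite{EL}.

If the tip is rounded, a curved shock stands in front of the body. This is the blunt body problem, one of the classical problems of gas dynamics (\cite{CF,Guderley,HP}). It is not a small perturbation of a uniform state, since the flow must stagnate at the nose and turn there through a right angle. The closest existence theorem known to us is due to Bae and Xiang \cite{BX}. For \emph{potential flow} past a blunted wedge, with the stand-off distance prescribed and the incoming Mach number \emph{sufficiently large}, they constructed a convex detached shock whose far field is the strong shock.

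A curved shock, however, creates vorticity. Moreover, the density ratio across a shock of the full Euler system is less than $(\gamma+1)/(\gamma-1)$, so a large Mach number does not make the flow behind the shock slow. That flow solves a coupled elliptic--hyperbolic system with a free boundary, a stagnation point, and an unknown entropy distribution of finite size. To our knowledge, the existence of a global detached shock for the full Euler system has remained open at every Mach number.

In their work on jets, Li, Shi, Tang and Xie \cite{LSTX} observed that the stream function equation for subsonic flows (see \cite{XX}) is an Euler--Lagrange equation however large the vorticity is. They also observed that its inhomogeneous term becomes small under rescaling. Both observations have counterparts below, where we solve the problem considered in \cite{BX} for the full Euler system, at all supersonic Mach numbers.

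\subsection{The problem and main results}
Steady plane flows of a polytropic gas with $\gamma>1$ satisfy
\begin{equation}\label{euler}
\nabla\cdot(\rho\bu)=0,\qquad \nabla\cdot(\rho\bu\otimes\bu)+\nabla p=0,\qquad \nabla\cdot(\rho\bu B)=0,
\end{equation}
where $B=\frac12|\bu|^2+\frac{\gamma p}{(\gamma-1)\rho}$. We write
\[
X=(x,y),\qquad \bu=(u,v)=q(\cos\theta,\sin\theta),\qquad c^2=\gamma p/\rho,\qquad M=q/c .
\]
The incoming state is normalized to
\begin{equation}\label{incoming}
\rho=1,\qquad \bu=(1,0),\qquad p=p_\infty=\frac1{\gamma M_\infty^2},\qquad M_\infty>1 .
\end{equation}
The largest angle through which a shock can turn this stream is the \emph{detachment angle} $\theta_d\in(0,\pi/2)$. For $|\theta|<\theta_d$, consider the strong shock with deflection $\theta$. We denote by $\fs(\theta)$ its slope $dx/dy$, and by $\fp(\theta)$ and $\fP(\theta)$ the pressure and the stagnation pressure behind it (see Section \ref{secpolar}).

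The body is symmetric about the $x$-axis and has its nose at the origin $O$. Its upper boundary is the curve $\sigma\mapsto\int_0^\sigma(\cos\Theta_b,\sin\Theta_b)$, $\sigma\ge0$, where
\begin{equation}\label{body}
\Theta_b\in C^\infty([0,\infty)),\qquad \theta_w\le\Theta_b\le\frac\pi2,\qquad \Theta_b(\sigma)=\theta_w\ \text{ for }\sigma\ge1,
\end{equation}
and $\theta_w\in(0,\pi/2)$. Up to the unit of length, this includes every smooth convex blunting of the wedge of half angle $\theta_w$. It also includes the wedge itself, $\Theta_b\equiv\theta_w$.

\begin{problem}\label{pb}
Given a stand-off distance $d>0$, find an even function $f$ with $f(0)=-d$ and a flow $(\rho,\bu,p)$, symmetric about the $x$-axis, with the following properties.
\begin{enumerate}
\item The shock $S=\{x=f(y)\}$ does not meet the body.
\item Between $S$ and the body the flow solves \eqref{euler}, and it is tangent to the body.
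\item Together with the state \eqref{incoming} in $\{x<f(y)\}$, it satisfies the Rankine--Hugoniot conditions and the entropy condition $p>p_\infty$ on $S$.
\end{enumerate}
\end{problem}

Let $\Omega$ be the part of the region between $S$ and the body in which $y>0$. Let $\psi$ be the stream function, so that $\nabla\psi=(-\rho v,\rho u)$ and $\psi=0$ on the axis.

\begin{thm}\label{main}
Let $\gamma>1$ and $M_\infty>1$, and let the body satisfy \eqref{body}.
\begin{enumerate}
\item[(i)] (Existence and properties) If $\theta_w<\theta_d$, there is $d_*\ge0$ such that for every $d>d_*$ Problem \ref{pb} has a solution with the following properties.
\begin{enumerate}
\item The function $f$ is smooth. The flow is smooth in $\overline\Omega\setminus\{O\}$ and continuous at $O$. The nose is the only stagnation point, and $0\le\theta\le\pi/2$ in $\Omega$.
\item The flow is uniformly subsonic. More precisely, $p\ge\fp(\theta_w)$, and $M$ does not exceed its value behind the strong shock with deflection $\theta_w$.
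\item The shock is strictly convex and $f'(y)\to\fs(\theta_w)$ as $y\to\infty$. The stagnation pressure is a strictly increasing function of $\psi$, which runs from $\fP(0)$ to $\fP(\theta_w)$. In particular the flow is rotational.
\item There are $C,\alpha>0$ such that
\begin{equation}\label{far}
|\theta-\theta_w|+|p-\fp(\theta_w)|\le C(1+|X|)^{-\alpha}\quad\text{in }\Omega .
\end{equation}
\end{enumerate}
\item[(ii)] (Stand-off distance) For the sharp wedge one can take $d_*=0$. If $\Theta_b(0)=\pi/2$, no solution as in (i) exists when $d$ is small.
\item[(iii)] (Critical angle) If $\theta_w>\theta_d$, Problem \ref{pb} has no solution with smooth shock for which, outside a compact set, the flow is smooth up to the boundary, $p$ and $1/p$ are bounded, and $M$ stays in a compact subinterval of $(0,1)$.
\end{enumerate}
\end{thm}

We add three comments.

\begin{rmk}
Neither the strength of the shock nor the variation of the entropy is assumed small. The incoming stream may be barely supersonic or hypersonic, and $\theta_w$ may be arbitrarily close to $\theta_d$.
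\end{rmk}

\begin{rmk}
For a sharp wedge with $\theta_w<\theta_d$, the theorem gives a continuum of piecewise smooth entropy solutions besides the two attached ones. They are dilations of one flow. By (c) and (d), they converge almost everywhere to the strong attached shock as $d\to0$. Thus the strong shock is not an isolated steady solution.
\end{rmk}

\begin{rmk}
As in \cite{BX}, the far field is the strong shock. Bow shocks with a supersonic far field, such as those in front of bounded obstacles, involve sonic lines and are not treated here. We do not prove uniqueness for given $d$.
\end{rmk}

The proof has the following main points.

We first write the Lagrangian \eqref{L} in streamline coordinates, where it is convex and invariant under translation in $x$. Hence $(\theta,p)$ solves a first order elliptic system whose matrix is essentially the Hessian of the Lagrangian. The entropy enters this matrix without derivatives. The shock becomes a fixed boundary carrying the condition $p=\fp(\theta)$, which we absorb into an antisymmetric part of the matrix. The De Giorgi--Nash estimate then produces a compact map for data of any size. The system for $(\theta,p)$ is classical. Its use in streamline coordinates for small perturbations of shocks can be found in \cite{Chen,Fang,CCF}, and the study of its level curves goes back to Nikol'skii (see \cite{NT}).

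This system degenerates at stagnation points, and there we return to the Euler--Lagrange equation for $\psi$. An energy estimate shows that the shock is uniformly smooth where it crosses the axis. By symmetry the vorticity is then $O(\psi)$, which excludes stagnation away from the nose. Near the nose the vorticity term is negligible after rescaling. A barrier shows that the flow is slow there when the nose is small compared with $d$. These estimates allow us to apply the Leray--Schauder degree, starting from the normal shock.

Section \ref{secstream} contains the stream function formulation. Approximate problems in a fixed domain are introduced in Section \ref{secapprox}, estimated in Section \ref{secest}, and solved in Section \ref{secexist}. The approximation is removed in Section \ref{secremove}, which proves part (i). Parts (ii) and (iii) are proved in Section \ref{seccritical}. A linear lemma is proved in the appendix.

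Throughout, $J(a,b)=(-b,a)$, and $B_r$ denotes the disc of radius $r$ centered at $O$.

\section{Stream function formulation and variational structure}\label{secstream}

The value of $B$ does not change across a shock or along a streamline. In our construction it is therefore the constant determined by \eqref{incoming}. We describe the entropy by the stagnation pressure $P$, so that
\begin{equation}\label{state}
q(p,P)^2=2B\Big(1-\big(\tfrac pP\big)^{\frac{\gamma-1}\gamma}\Big),\qquad
\rho(p,P)=\frac{\gamma}{(\gamma-1)B}\,p^{\frac1\gamma}P^{\frac{\gamma-1}\gamma}.
\end{equation}
The Mach number is a decreasing function of $p/P$. The state is subsonic exactly when $p>p_*(P):=(\frac2{\gamma+1})^{\gamma/(\gamma-1)}P$. With $m=\rho q$ one has
\begin{equation}\label{qder}
q_p=-\frac1m,\qquad k:=-q_{pp}=\frac{1-M^2}{\rho^2q^3},\qquad qq_P=\frac p{\rho P},\qquad (m^2)_p=-2\rho(1-M^2).
\end{equation}

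\subsection{The shock polar}\label{secpolar}
For a shock of slope $s=dx/dy$ put
\[
w=\frac1{1+s^2},\qquad \mu=\frac1{M_\infty^{2}},\qquad \Delta=\frac{2(w-\mu)}{\gamma+1}.
\]
The entropy condition is $w>\mu$, and the Rankine--Hugoniot conditions give (\cite{CF})
\begin{equation}\label{RH}
p=p_\infty+\Delta,\qquad \bu=(1-\Delta,\,s\Delta),\qquad \frac1\rho=1-\frac\Delta w .
\end{equation}

\begin{lem}\label{polar}
There is $s_d>0$ such that $\theta$ is an odd function of $s$ with positive derivative on $(-s_d,s_d)$ and with maximum $\theta_d$ at $s_d$. The state \eqref{RH} is subsonic for $|s|\le s_d$. As $|s|$ increases, $p$ strictly decreases and $P$ strictly increases.
\end{lem}

\begin{proof}
Let $D(w)=(w-\mu)(1-\Delta)-2w(1-w)$. From \eqref{RH},
\[
\frac{d\tan\theta}{ds}=\frac{2D(w)}{(\gamma+1)(1-\Delta)^2},\qquad w(c^2-q^2)=D(w)+\mu(1-w).
\]
The quadratic polynomial $D$ satisfies $D(\mu)<0<D(1)$, so it has exactly one zero in $(\mu,1)$. This gives the first two assertions. The monotonicity of $p$ is clear. Finally, \eqref{qder} and \eqref{RH} give
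\[
\frac p{\rho P}\,dP=q\,dq+\frac{dp}\rho=-\frac{\Delta^2}{2w^2}\,dw .\qedhere
\]
\end{proof}

Thus $\fs$, $\fp$ and $\fP$ are smooth on $(-\theta_d,\theta_d)$. The first is odd and increasing, and the other two are even. We write $p_0=\fp(0)$ and $P_0=\fP(0)$. Then
\begin{equation}\label{order}
\fp(\theta)\le p_0<P_0\le\fP(\theta).
\end{equation}

\subsection{The equation for the stream function}
For $m$ below its sonic value define
\begin{equation}\label{L}
L(m,P)=\max_{p_*(P)\le p\le P}\big\{p+m\,q(p,P)\big\}.
\end{equation}
By \eqref{qder} the maximum is attained at the subsonic state with $\rho q=m$, so $L=p+\rho q^2$. This is Bateman's Lagrangian \cite{Bateman}. It corresponds to the one in \cite{LSTX}, with $P$ in place of the Bernoulli function as the transported quantity. If $P=P(\psi)$, the Euler--Lagrange equation of $\int L(|\nabla\psi|,P(\psi))\,dX$ is
\begin{equation}\label{EL}
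\nabla\cdot\Big(\frac{\nabla\psi}\rho\Big)=\frac pP\,P'(\psi).
\end{equation}
The left side is minus the vorticity. By \eqref{qder}, equation \eqref{EL} is the component of the momentum equation normal to the streamlines.

The last identity in \eqref{qder} shows that $p$ and $\rho$ are smooth functions of $(m^2,P)$ in the subsonic range, including $m=0$. Hence \eqref{EL} takes the form
\begin{equation}\label{nondiv}
a^{ij}\partial_{ij}\psi=\mathfrak b\,P'(\psi),\qquad a^{ij}=\delta_{ij}+\frac{\partial_i\psi\,\partial_j\psi}{\rho^2(c^2-q^2)} .
\end{equation}
Here $a^{ij}$ and $\mathfrak b$ are smooth functions of $(\nabla\psi,P(\psi))$. The eigenvalues of $(a^{ij})$ are $1$ and $(1-M^2)^{-1}$, so stagnation causes no degeneracy in \eqref{nondiv}.

Let $e=(\cos\theta,\sin\theta)$ and $n=Je$. Every smooth solution of \eqref{euler} with $0<M<1$ satisfies $\partial_np=-\rho q^2\partial_e\theta$ and $(1-M^2)\partial_ep=\rho q^2\partial_n\theta$. Equivalently,
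\begin{equation}\label{phys}
J\nabla p=\cA\nabla\theta,\qquad \cA=\gamma pM^2\Big(e\otimes e+\frac{n\otimes n}{1-M^2}\Big).
\end{equation}
In particular,
\begin{equation}\label{second}
\nabla\cdot(\cA\nabla\theta)=0,\qquad \nabla\cdot\Big(\frac{\cA\nabla p}{\det\cA}\Big)=0,\qquad
dp\wedge d\theta=\cA\nabla\theta\cdot\nabla\theta\,dX .
\end{equation}

\subsection{The Lagrangian in streamline coordinates}
If $|\theta|<\pi/2$, the streamline $\psi=z$ is a graph $y=h(x,z)$, with
\begin{equation}\label{ab}
h_x=a:=\tan\theta,\qquad h_z=b:=\frac1{m\cos\theta}.
\end{equation}
The functional becomes $\iint\cL(h_x,h_z,P(z))\,dx\,dz$, where
\[
\cL(a,b,P)=\max_{p_*(P)\le p\le P}\big\{bp+q(p,P)\sqrt{1+a^2}\big\}.
\]
Let $D$ denote differentiation in $(a,b)$. Then $D\cL=(v,p)$. Differentiating the relation $b+q_p\sqrt{1+a^2}=0$ gives
\begin{equation}\label{hess}
D^2\cL=q\cos^3\theta\;e_1\otimes e_1+\frac{\cos\theta}k\,\beta\otimes\beta,\qquad e_1=(1,0),\quad \beta=\Big(-\frac{\sin\theta}m,\,1\Big).
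\end{equation}
This matrix is positive definite when $0<M<1$.

\begin{prop}\label{equiv}
Let $P=P(z)$ be smooth. Let $(\theta,p)$ be smooth in a simply connected domain of the $(x,z)$-plane, with $|\theta|<\pi/2$ and $p_*(P)<p<P$. Suppose that
\begin{equation}\label{jacobi}
J\nabla p=\frac{D^2\cL}{\cos^2\theta}\,\nabla\theta .
\end{equation}
Then there is a function $h$ satisfying \eqref{ab}. The local diffeomorphism $(x,z)\mapsto(x,h)$ carries $\theta$, $p$ and \eqref{state} to a solution of \eqref{euler} with stream function $z$.
\end{prop}

\begin{proof}
Since $P$ does not depend on $x$, differentiating $(v,p)=D\cL(a,b,P)$ gives $(v_x,p_x)=D^2\cL\,(a_x,b_x)$. Equation \eqref{jacobi} says that $(-p_z,p_x)=D^2\cL\,(a_x,a_z)$. As $\cL_{bb}>0$, the second components give $a_z=b_x$. The first components then give $v_x+p_z=0$.

The first identity yields $h$ and the conservation of mass. The second says that $v\,d\psi-p\,dx$ is closed, which is the conservation of $y$-momentum. The momentum equation in the direction $e$ is the relation $q_p=-1/m$, because $P$ is constant on streamlines. Since $e$ is not vertical, the full momentum equation follows. The energy equation holds because $B$ is constant.
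\end{proof}

\section{Approximate problems in a fixed domain}\label{secapprox}

In Sections \ref{secapprox}--\ref{secremove} we assume $\theta_w<\theta_d$ and fix $\theta_1\in(\theta_w,\theta_d)$. We rescale lengths so that the shock meets the axis at $F=(-1,0)$. The body then has inclination $\Theta_b(\sigma/\eps)$, where $\eps=1/d$. Unless stated otherwise, constants depend only on $\gamma$, $M_\infty$, $\theta_1$ and $\Theta_b$.

\subsection{Smooth walls}
The axis and the body together form a wall with a corner at $O$. We round off this corner and deform the wall to a straight line. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For $0<2\delta<\eps<1/4$ put
\begin{equation}\label{walls}
\Theta(\sigma)=\begin{cases}
\lambda\theta_w\,\chi(\frac\sigma\delta),&0\le\lambda\le1,\\[2pt]
\theta_w\,\chi(\frac\sigma\delta)+(\lambda-1)\chi(\frac\sigma\delta-1)\big(\Theta_b(\frac\sigma\eps)-\theta_w\big),&1\le\lambda\le2-\delta .
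\end{cases}
\end{equation}
Let $\Gamma$ be the curve $\sigma\mapsto\int_0^\sigma(\cos\Theta,\sin\Theta)$, $\sigma\ge-1$. These walls have the following properties.
\begin{itemize}
\item One has $0\le\Theta\le\max\Theta<\pi/2$, so $\Gamma$ is a graph $y=g(x)$, $x\ge-1$.
\item The curved part of $\Gamma$ lies in $\overline{B_\eps}$. Beyond it, $\Theta=\bar\theta:=\min\{\lambda,1\}\theta_w$.
\item If $\lambda\le1$, then $\Theta'\ge0$.
\item If $\lambda\ge1$, then $\Theta'\ge-C/\eps$. Moreover $\Theta$ is nondecreasing for $\sigma\le\delta$, and $\Theta\ge\theta_w$ for $\sigma\ge\delta$.
\end{itemize}

\subsection{Reformulation in a quadrant}
On the shock $\psi=y$, so in streamline coordinates the shock is $x=f(z)$. Set $t=x-f(z)$. The flow region becomes the quadrant $\cQ=\{t>0,\ z>0\}$, with sides $\Sigma=\{t=0\}$ and $W=\{z=0\}$. The shock and the entropy are determined by the trace of $\theta$ on $\Sigma$:
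\begin{equation}\label{trace}
f(0)=-1,\qquad f'(z)=\fs(\theta(0,z)),\qquad P(z)=\fP(\theta(0,z)).
\end{equation}
We have $\nabla_{x,z}=E\nabla_{t,z}$, where $E=\big(\begin{smallmatrix}1&0\\-f'&1\end{smallmatrix}\big)$ and $E^TJE=J$. Hence we are led to the problem
\begin{equation}\label{approx}
\left\{\begin{aligned}
&J\nabla p=A\nabla\theta&&\text{in }\cQ,\\
&p=\fp(\theta)&&\text{on }\Sigma,\\
&\theta=\arctan g'(t-1)&&\text{on }W,\\
&\theta\to\bar\theta&&\text{as }t+z\to\infty,
\end{aligned}\right.
\qquad\quad A=\frac{E^T(D^2\cL)E}{\cos^2\theta}.
\end{equation}
The matrix $A$ is a smooth function of the three numbers $\theta(t,z)$, $p(t,z)$ and $\theta(0,z)$.

Let $\hat\fp$ be a smooth even function on $\R$, with bounded derivatives, which equals $\fp$ on $[-\theta_1,\theta_1]$. Put $\varpi=p-\hat\fp(\theta)$. If $|\theta|\le\theta_1$ on $\Sigma$, the first two lines of \eqref{approx} become
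\begin{equation}\label{skew}
J\nabla\varpi=\tilde A\nabla\theta\ \text{ in }\cQ,\qquad \varpi=0\ \text{ on }\Sigma,\qquad \tilde A=A-\hat\fp'(\theta)J .
\end{equation}
The added term is bounded and antisymmetric, so it does not affect ellipticity. Thus $\theta$ solves $\nabla\cdot(\tilde A\nabla\theta)=0$ with zero conormal derivative on $\Sigma$.

We call a continuous solution $(\theta,p)\in H^1_{loc}(\overline\cQ)$ of \eqref{approx} \emph{admissible} if
\begin{equation}\label{adm}
\sup|\theta|<\frac\pi2,\qquad |\theta|\le\theta_1\ \text{ on }\Sigma,\qquad \fp(\theta_1)\le p\le\sup p<P_0 .
\end{equation}
For such a solution $P_0\le P\le\fP(\theta_1)$, and hence $p/P\ge\fp(\theta_1)/\fP(\theta_1)$. By Lemma \ref{polar} there is a constant $M_1$ with
\begin{equation}\label{subsonic}
0<M\le M_1<1,\qquad C^{-1}\le\rho\le C,\qquad m\le C .
\end{equation}
For each admissible solution $A$ is uniformly elliptic. The ellipticity constant depends on the two strict inequalities in \eqref{adm}, and the main task of Section \ref{secest} is to control it.

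\subsection{Regularity of admissible solutions}

\begin{lem}\label{reg}
Let $(\theta,p)$ be admissible, and let $D_R$ be a disc of radius $R<1$ centered on $\Sigma$. Suppose that $|\theta|\le\theta_2<\pi/2$ and $p\le P_0-\kappa$ in $\cQ\cap D_R$, with $\kappa>0$. Then $(\theta,p)$ is smooth in $\overline\cQ\cap D_{R/2}$, and each $C^j$ norm there is bounded in terms of $j,R,\theta_2,\kappa$. If $D_R$ is centered at the corner, the same bounds hold near $z=0$ for the even extensions of $f$ and $P$.
\end{lem}

\begin{proof}
On $W\cap D_R$ one has $\theta=0$. Extend $\theta$ oddly and $p$ evenly in $z$. By \eqref{hess}, changing the signs of $\theta$ and $f'$ conjugates $A$ by $\operatorname{diag}(1,-1)$. Also $\hat\fp$ is even. Hence \eqref{skew} holds in the half disc $D_R\cap\{t>0\}$, with controlled ellipticity.

The De Giorgi--Nash estimate bounds $\theta$ in $C^\alpha$ on a smaller half disc. The inequality of Caccioppoli and the lemma of Morrey then bound $\varpi$ in $C^\alpha$, as in the proof of Lemma \ref{linear}.

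Suppose that $(\theta,p)$ is bounded in $C^{j,\alpha}$ on a half disc. Then so is $\tilde A$. The Schauder estimate for the conormal problem (\cite{Lieberman}) bounds $\theta$ in $C^{j+1,\alpha}$ on a slightly smaller half disc, and $J\nabla p=A\nabla\theta$ gives the same bound for $p$. The lemma follows by induction and \eqref{trace}.
\end{proof}

\begin{lem}\label{flow}
An admissible solution is smooth in $\overline\cQ$ and satisfies $0\le\theta\le\max\Theta$. Moreover $p\to\fp(\bar\theta)$ at infinity. It defines a smooth solution of \eqref{euler} in
\[
\Omega=\{x>f(y),\ y>g(x)\},
\]
which is tangent to $\Gamma$ and satisfies \eqref{RH} on $S=\{x=f(y),\ y\ge0\}$.
\end{lem}

\begin{proof}
The bounds for $\theta$ and the limit of $p$ follow from Lemma \ref{linear}, applied to \eqref{skew}. By Lemma \ref{reg} the solution is smooth near $\Sigma$, so $f$ and $P$ are smooth. The same induction, with the interior and Dirichlet estimates of Schauder, gives smoothness in $\overline\cQ$.

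Let $h$ be given by Proposition \ref{equiv}, with $h(-1,0)=0$. Then $h(x,0)=g(x)$. By \eqref{trace} and the condition on $\Sigma$, the state at $(f(z),z)$ is the state \eqref{RH} with $s=f'(z)$. Therefore
\[
\frac d{dz}h(f(z),z)=\frac{sv+1/\rho}u=\frac{s^2\Delta+1-(1+s^2)\Delta}{1-\Delta}=1,
\]
and $h(f(z),z)=z$.

Since $0\le f'\le\fs(\theta_1)$, for each $x>-1$ the set $\{z>0:f(z)<x\}$ is an interval $(0,Z)$, possibly with $Z=\infty$. On it $h_z\ge C^{-1}$, so $h(x,\cdot)$ increases from $g(x)$ to $Z$. Hence $(x,z)\mapsto(x,h)$ is a diffeomorphism onto $\Omega$.
\end{proof}

We call these flows \emph{admissible flows}.

\section{Uniform estimates}\label{secest}

The estimates in this section are carried out in the physical plane. Their constants do not depend on $\eps$, $\delta$, $\lambda$, or on the strict inequalities in \eqref{adm}. By \eqref{subsonic}, the matrix $\cA$ is bounded and equation \eqref{nondiv} is uniformly elliptic.

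\subsection{Maximum principles}

\begin{lem}\label{mp}
Consider an admissible flow, and let $U\subset\overline\Omega$ be connected and relatively open.
\begin{enumerate}
\item[(i)] If $\theta$ attains its maximum or minimum over $U$ at a point not on $\Gamma$, then $\theta$ is constant in $U$.
\item[(ii)] If $p$ attains its maximum (minimum) over $U$ at a point not on $S$, then either $p$ is constant in $U$, or the point lies on $\Gamma$ and $\Theta'>0$ ($\Theta'<0$) there.
\end{enumerate}
\end{lem}

\begin{proof}
At interior points apply the strong maximum principle to \eqref{second}. At an extremum of $\theta$ on $S$, the tangential derivatives of $\theta$ and of $p=\fp(\theta)$ vanish. By \eqref{phys} the conormal derivative of $\theta$ vanishes too, and Hopf's lemma gives (i). On $\Gamma$ the vector $n$ is the inner normal and $\partial_np=-\rho q^2\Theta'$. So Hopf's lemma also gives (ii).
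\end{proof}

\subsection{The foot of the shock}

\begin{lem}\label{foot}
There are $r_1\in(0,1/4)$ and $z_0>0$ such that every admissible flow satisfies $\partial_y\psi\ge C^{-1}$ in $\Omega\cap B_{r_1}(F)$, and
\begin{equation}\label{Pest}
\|P\|_{C^j([0,z_0])}\le C_j\ \text{ for all }j,\qquad |P'(z)|\le Cz\ \text{ for }0\le z\le z_0 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. Energy estimate.} Let $\zeta$ be a cutoff function supported in $B_{1/2}(F)$ and equal to $1$ in $B_{1/4}(F)$. Since $\cA$ is symmetric, positive and bounded, $|\nabla p|^2\le C\cA\nabla\theta\cdot\nabla\theta$. By \eqref{second} and Stokes' theorem,
\[
\frac1C\int_\Omega\zeta^2|\nabla p|^2\le\int_\Omega\zeta^2\,dp\wedge d\theta=\int_\Omega\theta\,d(\zeta^2)\wedge dp-\int_{\partial\Omega}\zeta^2\theta\,dp .
\]
On the axis $\theta=0$. On $S$ one has $\theta\,dp=dG(\theta)$, where $G(\theta)=\int_0^\theta\tau\fp'(\tau)\,d\tau$ is bounded. An integration by parts along the Lipschitz curve $S$ bounds the last term by a constant. Since $|\theta|\le\pi/2$, Young's inequality gives
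\begin{equation}\label{energy}
\int_{\Omega\cap B_{1/4}(F)}|\nabla p|^2\le C .
\end{equation}

\emph{Step 2. No stagnation near $F$.} As $f$ is nondecreasing, each small circle about $F$ meets $\Omega$ in one arc, which joins the axis to $S$. We use the Courant--Lebesgue argument. By \eqref{energy}, for small $\varrho$ there is such an arc, with radius in $(\varrho,\sqrt\varrho)$, on which $\operatorname{osc}p\le C|\log\varrho|^{-1/2}$.

On $S$ one has $p\le p_0$. Fix $\varrho$ so small that $p\le\frac12(p_0+P_0)$ on the arc. Since $\Theta'=0$ on the axis, Lemma \ref{mp}(ii) gives this bound in $\Omega\cap B_\varrho(F)$. As $P\ge P_0$, it follows that $q\ge C^{-1}$ there.

\emph{Step 3. Smoothness.} In $\Omega\cap B_\varrho(F)$ we now have $|\nabla\theta|\le C|\nabla p|$. Repeat Step 2 for $\theta$, which vanishes on the axis, using Lemma \ref{mp}(i). This gives $r_1<\varrho$ such that $0\le\theta\le\pi/4$ in $\Omega\cap B_{r_1}(F)$. Hence $\partial_y\psi=m\cos\theta\ge C^{-1}$ there.

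The streamlines in this set have slope at most $1$. So in the variables $(t,z)$ the set contains a quarter disc of fixed radius about the corner. Lemma \ref{reg} now gives \eqref{Pest}, the second estimate because $P$ is even.
\end{proof}

\subsection{Absence of stagnation}
Let $N$ be the open $4r$-neighborhood of the segment $[-1+r_1/2,\,0]\times\{0\}$. The shock lies in $\{x\le-1+\fs(\theta_1)y\}$. Also $|\nabla\psi|\le C$, and $\psi=0$ on $\Gamma$. We may therefore fix $r\in(0,1/8)$ so small that, for every admissible flow, $N$ does not meet $S$ and $\psi\le z_0$ in $N\cap\Omega$. By \eqref{nondiv} and \eqref{Pest},
\begin{equation}\label{linpsi}
|a^{ij}\partial_{ij}\psi|\le C\psi\qquad\text{in }N\cap\Omega .
\end{equation}
From now on $\sqrt\eps<r$.

\begin{lem}\label{compact}
Consider a sequence of admissible flows whose wall angles $\Theta_j$ converge, locally with all derivatives, on $[-1,\infty)\setminus\{0\}$. Then a subsequence of the stream functions converges with all derivatives, locally in $N\setminus\{O\}$ and up to the wall. The limit is a solution of \eqref{euler} with
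\[
q>0\qquad\text{and}\qquad p<P_0
\]
at all points of $N\setminus\{O\}$ on or above the limiting wall. If the $\Theta_j$ converge smoothly at $0$ as well, the point $O$ need not be excluded.
\end{lem}

\begin{proof}
The gradients $\nabla\psi_j$ are bounded, \eqref{nondiv} is uniformly elliptic, and \eqref{Pest} holds. The interior and boundary H\"older estimates for the gradient, followed by the Schauder estimates (\cite[Chapters 13 and 6]{GT}), give the convergence.

The limiting domain is connected. In it the limit $\psi$ is nonnegative and satisfies \eqref{linpsi}, and $\psi\not\equiv0$ by Lemma \ref{foot}. By the strong maximum principle and Hopf's lemma, $\psi>0$ inside and $\nabla\psi\ne0$ on the wall.

Let $V=\partial_y\psi-\partial_x\psi$. Since $0\le\theta_j\le\pi/2$, one has $V\ge|\nabla\psi|$. Differentiating \eqref{nondiv} gives a homogeneous linear elliptic equation for $V$ with smooth coefficients. As $V\ge0$ and $V\not\equiv0$, it follows that $V>0$ inside. Thus $q>0$.

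On the wall $P=P_0$ and $q>0$, so $p<P_0$. Inside, $p\le P_0$ by \eqref{adm}. The strong maximum principle for \eqref{second} makes this inequality strict.
\end{proof}

\subsection{The deflection at the shock}

\begin{lem}\label{deflection}
If $\eps$ is small enough, every admissible flow satisfies $\theta\le\theta_w$ in $\Omega\setminus B_r$. In particular this holds on $S$.
\end{lem}

\begin{proof}
For $\lambda\le1$ this is contained in Lemma \ref{flow}. Let $\lambda\ge1$.

\emph{Step 1. The excess has small energy.} For $\tau>0$ let $\phi=(\theta-\theta_w-\tau)^+$. This function has bounded support and vanishes on $\Gamma\setminus B_\eps$. Let $\zeta$ be the logarithmic cutoff which is $0$ in $B_\eps$ and $1$ outside $B_{\sqrt\eps}$.

Multiply the first equation in \eqref{second} by $\zeta^2\phi$ and integrate by parts. By \eqref{phys}, the boundary term is $\pm\int_S\phi\,\fp'(\theta)\,d\theta$. It vanishes, because the integrand is the differential of a function of $\theta$ that is zero at both ends of $S$. Hence
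\[
\int_\Omega\zeta^2\cA\nabla\phi\cdot\nabla\phi\le4\int_\Omega\phi^2\cA\nabla\zeta\cdot\nabla\zeta\le\frac C{|\log\eps|}.
\]
Letting $\tau\to0$, we obtain the same bound for $\phi=(\theta-\theta_w)^+$.

\emph{Step 2. Conclusion.} By Lemma \ref{mp}(i), it suffices to prove $\theta\le\theta_w$ on $\Omega\cap\partial B_r$. Suppose that this fails for a sequence of flows with $\eps_j\to0$. Their walls converge to the union of the axis and the side of the sharp wedge.

In the limit given by Lemma \ref{compact} we have $q>0$, so Step 1 shows that $\nabla(\theta-\theta_w)^+=0$. Since $\theta=0$ on the axis, $\theta\le\theta_w$. By the strong maximum principle, $\theta<\theta_w$ off the wedge. By Hopf's lemma, $\partial_n\theta<0$ on the wedge.

Near $\partial B_r$ the convergence is in $C^1$, and $\theta_j=\theta_w$ on the inclined part of the $j$-th wall. Hence $\theta_j\le\theta_w$ on $\Omega_j\cap\partial B_r$ for large $j$, a contradiction.
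\end{proof}

\subsection{The speed at the nose}

\begin{lem}\label{nose}
There is $\nu\in(1,2)$ such that every admissible flow with $\lambda\ge1$ satisfies
\begin{equation}\label{noseest}
\psi\le C|X-(\delta,0)|^\nu\ \text{ in }\Omega\cap B_{2r},\qquad q\le C\eps^{\nu-1}\ \text{ on }\Gamma\cap\overline{B_\eps}.
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1. Growth of $\psi$.} Let $(\varrho,\varphi)$ be polar coordinates about $(\delta,0)$. Since $\Theta\ge\theta_w$ for $\sigma\ge\delta$, the domain $\Omega$ lies in the sector $\theta_w\le\varphi\le\pi$. Choose $\omega>1$ with $\omega(\pi-\theta_w)<\pi$, and put
\[
\Psi=\varrho^\nu\cos\Big(\omega\big(\varphi-\tfrac{\pi+\theta_w}2\big)\Big).
\]
Barriers of this kind are due to Miller \cite{Miller}. The cosine has a positive lower bound in the sector. For $\nu=1$, the Hessian of $\Psi$ has eigenvalues $0$ and $(1-\omega^2)\Psi/\varrho^2$. By uniform ellipticity and continuity in $\nu$, there is $\nu\in(1,2)$ with
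\[
a^{ij}\partial_{ij}\Psi\le-C^{-1}\varrho^{\nu-2}.
\]
By \eqref{linpsi} and the maximum principle in $\Omega\cap B_{2r}$, a fixed multiple of $\Psi$ dominates $\psi$. This is the first estimate.

\emph{Step 2. Rescaling.} Let $X_0\in\Gamma\cap\overline{B_\eps}$. In coordinates rotated by $\pi/4$, the wall is a graph with slope at most $1$ in absolute value and with second derivative at least $-C/\eps$. So there is a disc of radius $c_0\eps$ below the wall which touches it at $X_0$. Here $c_0\in(0,1/4)$ is a constant.

The function $\hat\psi(Y)=\psi(X_0+\eps Y)/\eps$ satisfies
\[
0\le\hat\psi\le C\eps^{\nu-1},\qquad |a^{ij}\partial_{ij}\hat\psi|\le C\eps\qquad\text{for }|Y|\le1
\]
in the rescaled flow region. Thus the vorticity term is of lower order, as in \cite{LSTX}. Let $Y_0$ be the center of the rescaled disc. For large $K$, the function
\[
C\eps^{\nu-1}\big(e^{-Kc_0^2}-e^{-K|Y-Y_0|^2}\big)
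\]
is an upper barrier for $\hat\psi$ in $c_0<|Y-Y_0|<2c_0$, and it vanishes at $Y=0$. Hence $|\nabla\psi(X_0)|\le C\eps^{\nu-1}$.
\end{proof}

\begin{prop}\label{apriori}
There is $\eps_0>0$ such that every admissible flow with $\eps\le\eps_0$ satisfies
\begin{equation}\label{improved}
0\le\theta\le\theta_w\ \text{ in }\Omega\setminus B_r,\qquad p\ge\fp(\theta_w)\ \text{ in }\Omega .
\end{equation}
\end{prop}

\begin{proof}
The first assertion is Lemma \ref{deflection}. It gives $p\ge\fp(\theta_w)$ on $S$, and the same bound holds at infinity. If $\inf p<\fp(\theta_w)$, then by Lemma \ref{mp}(ii) the infimum is attained at a point of $\Gamma$ where $\Theta'<0$. Such points exist only for $\lambda>1$, and they lie in $\overline{B_\eps}$. There $P=P_0$ and $q\le C\eps^{\nu-1}$. So $p>p_0\geq\fp(\theta_w)$ there when $\eps$ is small, a contradiction.
\end{proof}

\section{Existence and convexity for the approximate problem}\label{secexist}

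\begin{prop}\label{exist}
Let $0<2\delta<\eps\le\eps_0$. Then \eqref{approx} has an admissible solution for every $\lambda\in[0,2-\delta]$.
\end{prop}

\begin{proof}
\emph{Step 1. Distance from stagnation.} We claim that there is $\kappa=\kappa(\eps,\delta)>0$ such that $p\le P_0-2\kappa$ for all admissible flows and all $\lambda$.

Otherwise there are flows with $\sup p_j\to P_0$ and $\lambda_j\to\lambda$. On $S$ and at infinity $p_j\le p_0$. By Lemma \ref{mp}(ii), for large $j$ the supremum is therefore attained on the curved part of the wall. The walls converge smoothly everywhere, so this contradicts Lemma \ref{compact}. We may assume $2\kappa<P_0-p_0$.

\emph{Step 2. The compact map.} Choose $\theta_2<\pi/2$ larger than $\max\Theta$ for all $\lambda$. Let $\mathcal X$ be the Banach space of pairs of continuous functions on $\overline\cQ\cup\{\infty\}$. Put
\[
\mathcal U=\big\{(\theta,p)\in\mathcal X:\ |\theta|<\theta_2,\ \ \fp(\theta_1)<p<P_0-\kappa,\ \ |\theta|<\theta_1\text{ on }\Sigma\cup\{\infty\}\big\}.
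\]
This set is open and bounded, and it contains the constant $(0,p_0)$.

Given an element of $\overline{\mathcal U}$, form the matrix $\tilde A$ from it by \eqref{trace}, \eqref{approx} and \eqref{skew}. These matrices are uniformly elliptic, with one constant for all of $\overline{\mathcal U}$. Let $(\theta,\varpi)$ be the solution of the resulting linear problem given by Lemma \ref{linear}, with the data on $W$ as in \eqref{approx}. Define $T_\lambda$ to send the given element to $(\theta,\varpi+\hat\fp(\theta))$.

By the H\"older and decay estimates in Lemma \ref{linear}, the map $T:[0,2-\delta]\times\overline{\mathcal U}\to\mathcal X$ has relatively compact range. If its arguments converge, the matrices and the boundary data converge uniformly. The solutions are bounded in $H^1_{loc}$, and every limit point solves the limiting problem. By uniqueness, $T$ is continuous.

\emph{Step 3. The degree.} A fixed point of $T_\lambda$ in $\overline{\mathcal U}$ is an admissible solution. By Lemma \ref{flow}, Proposition \ref{apriori} and Step 1, it lies in $\mathcal U$. Moreover $T_0$ is the constant map $(0,p_0)$, which corresponds to the normal shock. Hence the Leray--Schauder degree $\deg(I-T_\lambda,\mathcal U,0)$ equals $1$ for all $\lambda$ (\cite{LS}), and $T_\lambda$ has a fixed point.
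\end{proof}

\begin{lem}\label{convex}
For an admissible flow with $\eps\le\eps_0$ and $\lambda\ge1$, the angle $\theta$ is nondecreasing along $S$.
\end{lem}

\begin{proof}
On $S$ one has $0\le\theta\le\theta_w$. Suppose that there are points $X_1,X_2\in S$, with $X_1$ below $X_2$, and a number $\tau\in(0,\theta_w)$ such that $\theta(X_1)>\tau>\theta(X_2)$. Let $U_1$ be the component of $\{\theta>\tau\}$ in $\overline\Omega$ which contains $X_1$. Let $U_2$ be the component of $\{\theta<\tau\}$ which contains $X_2$.

Since $\theta\to\theta_w$ at infinity, $U_2$ is bounded. By Lemma \ref{mp}(i) it contains a point $Y_2\in\Gamma$. If $U_1$ is bounded, it contains a point $Y_1\in\Gamma$ for the same reason. If $U_1$ is unbounded, it contains a neighborhood of infinity, and again a point $Y_1\in\Gamma$.

Along $\Gamma$, the angle $\Theta$ is nondecreasing until it reaches $\theta_w$, and it is at least $\theta_w$ afterwards. Hence $Y_2$ precedes $Y_1$, and the order of the points along $\partial\Omega$ is $X_2,X_1,Y_2,Y_1$. A path from $X_2$ to $Y_2$ in $U_2$ must then meet a path from $X_1$ to $Y_1$ in $U_1$. This is impossible.
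\end{proof}

\section{Removal of the approximation and the far field behavior}\label{secremove}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $d_*=1/\eps_0$ and $\eps=1/d<\eps_0$. Take $\delta_j\to0$ and $\lambda_j=2-\delta_j$, and let the corresponding flows be given by Proposition \ref{exist}. Their walls converge, smoothly away from $O$, to the union of the axis and the upper side of the body. Constants may now depend on $\eps$, but not on $j$.

\emph{Step 1. Uniform ellipticity outside $B_r$.} Pass to the subsequence given by Lemma \ref{compact}. There is $\kappa\in(0,P_0-p_0)$ such that $p_j\le P_0-\kappa$ on $\Omega_j\cap\partial B_r$ for large $j$. Outside $B_r$ the walls are straight. By Lemma \ref{mp}(ii) and \eqref{improved},
\begin{equation}\label{outside}
\fp(\theta_w)\le p_j\le P_0-\kappa,\qquad 0\le\theta_j\le\theta_w\qquad\text{in }\Omega_j\setminus B_r .
\end{equation}

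The shock has distance at least $3r$ from $B_r$, and outside $B_r$ the streamlines have slope at most $\tan\theta_w$. Thus \eqref{outside} holds in the strip $\{t<3r\cos\theta_w\}$ of $\cQ$. Points of $B_r$ have $t\le1+r$ and $z\le z_0$, so \eqref{outside} also holds outside a fixed bounded subset of $\cQ$.

\emph{Step 2. The limit.} By Step 1 and Lemma \ref{reg}, the even functions $f_j$ and $P_j$ are locally bounded with all their derivatives. Extend $\psi_j$ oddly in $y$. It solves \eqref{nondiv}, has bounded gradient, equals $y$ on the shock and vanishes on the wall. By the estimates used in Lemma \ref{compact}, a subsequence of $(f_j,P_j,\psi_j)$ converges locally with all derivatives, up to the boundary, away from $O$.

The limit solves \eqref{euler}, is tangent to the body, and satisfies \eqref{RH} on the shock. The shock does not meet the body, because it avoids $N$, and $\psi=y$ on it while $\psi=0$ on the body. So the limit solves Problem \ref{pb}.

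By Lemma \ref{compact} and \eqref{outside}, $q>0$ away from $O$. The bounds $0\le\theta\le\pi/2$, $p\ge\fp(\theta_w)$ and $P\le\fP(\theta_w)$ pass to the limit. The last two give (b).

\emph{Step 3. The nose.} By \eqref{noseest}, $\psi\le C|X|^\nu$ near $O$. Hence the functions $\psi(\varrho Y)/\varrho$ tend to zero uniformly for $\frac12<|Y|<2$ as $\varrho\to0$. They have bounded gradients and solve uniformly elliptic equations with right sides of size $O(\varrho)$. They vanish on walls that converge smoothly to straight segments. They are therefore bounded in $C^{1,\alpha}$ on a smaller annulus, and their gradients tend to zero there. So $q\to0$ and $p\to P_0$ as $X\to O$. This proves (a).

\emph{Step 4. The far field.} By Step 1 and the last assertion of Lemma \ref{linear},
\[
|\theta_j-\theta_w|+|p_j-\fp(\theta_w)|\le C(1+t+z)^{-\alpha}.
\]
We have $x=f_j(z)+t$. Following a streamline from the shock and using \eqref{outside}, we also get $y\le z+t\tan\theta_w+r$. Hence $|X|\le C(1+t+z)$, and \eqref{far} follows in the limit.

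\emph{Step 5. Strict convexity.} By Lemma \ref{convex} and \eqref{far}, $\theta$ is nondecreasing along $S$ and runs from $0$ to $\theta_w$. Suppose that $\theta$ is constant on an arc of $S$. Then so is $p$, and \eqref{phys} gives $\nabla\theta=0$ on the arc. By unique continuation for the first equation in \eqref{second} (\cite[Section 17.2]{Hormander}), $\theta$ is constant in $\Omega$. This is false, since $\theta=0$ on the axis and $\theta\ge\theta_w$ on the body.

Thus $\theta$ is strictly increasing along $S$. By \eqref{trace} and Lemma \ref{polar}, so are $f'$ and $P$. By \eqref{EL} the vorticity does not vanish identically. This proves (c).
\end{proof}

\section{The stand-off distance and the critical angle}\label{seccritical}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
The sharp wedge and the system \eqref{euler} are invariant under dilations. So a solution for one value of $d$ gives a solution for every $d>0$.

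Let $\Theta_b(0)=\pi/2$. The upper side of the body is a graph $x=x_b(y)$, with $x_b(y)=o(y)$ as $y\to0$. For a solution as in (i) one has $f\ge-d$ and $|\nabla\psi|\le m_*$, where $m_*$ is the sonic value of $m$ for $P=\fP(\theta_w)$. Integrating $\partial_x\psi$ from the shock to the body at height $y$ gives $y\le m_*(d+x_b(y))$. Hence
\[
d\ge\sup_{y>0}\Big(\frac y{m_*}-x_b(y)\Big)>0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(iii)]
Suppose that such a solution exists. Choose $R_0>d$ so large that, outside $B_{R_0}$, the body is straight and the hypotheses hold. There the matrix $\cA$ in \eqref{phys} is uniformly elliptic. The entropy condition gives $|f'|<\sqrt{M_\infty^2-1}$.

For large $R$, let $\zeta$ be a cutoff function supported in $B_{2R}\setminus B_{R_0}$ and equal to $1$ in $B_R\setminus B_{2R_0}$. We can arrange that $\int|\nabla\zeta|^2$ and $\int_S|\nabla\zeta|$ are bounded independently of $R$. By \eqref{second},
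\[
\frac1C\int_\Omega\zeta^2|\nabla\theta|^2\le\int_\Omega\zeta^2\,dp\wedge d\theta=\int_{\partial\Omega}\zeta^2p\,d\theta-\int_\Omega p\,d(\zeta^2)\wedge d\theta .
\]
On the straight wall $d\theta=0$. On $S$, by \eqref{RH}, the form $p\,d\theta$ is the differential of a bounded function of $f'$. So the boundary term is bounded. Young's inequality and the limit $R\to\infty$ give
\[
\int_{\Omega\setminus B_{2R_0}}|\nabla\theta|^2<\infty .
\]

On the other hand, every circle $\partial B_R$ with $R>2R_0$ contains an arc in $\overline\Omega$ from the body to the shock. At one end the flow is parallel to the body, and at the other $|\theta|\le\theta_d$. Hence the integral of $|\nabla\theta|^2$ over the arc is at least $(\theta_w-\theta_d)^2/(\pi R)$. This is not integrable in $R$, a contradiction.
\end{proof}

\appendix
\section{A linear problem in the quadrant}

\begin{lem}\label{linear}
Let $\tilde A$ be a measurable matrix on $\cQ$, not necessarily symmetric, with $\tilde A\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2$ and $|\tilde A|\le\Lambda$. Let $\vartheta$ be Lipschitz on $[0,\infty)$, with $\vartheta=\bar\theta$ on $[R_0,\infty)$. Then there is exactly one continuous pair $(\theta,\varpi)\in H^1_{loc}(\overline\cQ)$ such that
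\[
J\nabla\varpi=\tilde A\nabla\theta\ \text{ in }\cQ,\qquad \theta=\vartheta\ \text{ on }W,\qquad \varpi=0\ \text{ on }\Sigma,\qquad \theta\to\bar\theta\ \text{ at infinity}.
\]
It satisfies $\min\vartheta\le\theta\le\max\vartheta$, and
\begin{equation}\label{linest}
\|(\theta,\varpi)\|_{C^\alpha(\overline\cQ)}\le C,\qquad |\theta-\bar\theta|+|\varpi|\le C(1+t+z)^{-\alpha}.
\end{equation}
Here $\alpha=\alpha(\Lambda)>0$, and $C$ depends on $\Lambda$, $R_0$ and $\|\vartheta\|_{C^{0,1}}$. For $t+z>4R_0$, the constants in the second estimate depend only on $R_0$, $\sup|\vartheta|$ and the ellipticity of $\tilde A$ in $\{t+z>R_0\}$.
\end{lem}

\begin{proof}
Extend $\vartheta$ evenly in $t$. Extend $\tilde A$ to the half plane $\{z>0\}$ by $\tilde A(-t,z)=\mathcal R\tilde A(t,z)\mathcal R$, where $\mathcal R=\operatorname{diag}(-1,1)$. Solve $\nabla\cdot(\tilde A\nabla\theta)=0$ in large half discs, with $\theta=\vartheta$ on the diameter and $\theta=\bar\theta$ on the semicircle. The maximum principle and the De Giorgi--Nash estimates (\cite[Chapter 8]{GT}) give the bounds for $\theta$ and a uniform H\"older bound.

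For $R\ge R_0$, let $\omega(R)$ be the supremum of $|\theta-\bar\theta|$ outside the half disc of radius $R$. In that exterior region the functions $\omega(R)\pm(\theta-\bar\theta)$ are nonnegative solutions, and they equal $\omega(R)$ on $\{z=0\}$. Apply the boundary H\"older estimate and Harnack's inequality along the semicircle of radius $2R$, and then the maximum principle outside it. This gives
\[
\omega(2R)\le\eta\,\omega(R),\qquad \eta=\eta(\Lambda)<1 .
\]
Letting the half discs exhaust the half plane, we obtain a solution $\theta$ that satisfies \eqref{linest}. It is unique by the maximum principle, and hence even in $t$.

Evenness means that the divergence free field $\tilde A\nabla\theta$ has no flux through $\Sigma$. So $\tilde A\nabla\theta=J\nabla\varpi$ for a unique $\varpi$ that vanishes on $\Sigma$. Conversely, for any pair as in the statement, the even extension of $\theta$ solves the problem in the half plane. This proves uniqueness.

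Caccioppoli's inequality and the H\"older bound for $\theta$ give
\[
\int_{D}|\nabla\varpi|^2\le\Lambda^2\int_{D}|\nabla\theta|^2\le C\varrho^{2\alpha}
\]
for the intersection $D$ of $\cQ$ with any disc of radius $\varrho\le1$. By Morrey's lemma, $\varpi$ is uniformly H\"older continuous. The same argument, rescaled to a quarter annulus of large radius $R$, bounds the oscillation of $\varpi$ there by $CR^{-\alpha}$. Since $\varpi=0$ on $\Sigma$, the estimate \eqref{linest} follows. The proofs of the two decay estimates use $\tilde A$ only in $\{t+z>R_0\}$, which gives the last assertion.
\end{proof}

\end{document}
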